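\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\act}{\triangleright}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Irreducible representations of skein algebras \protect\\ at odd roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We classify the irreducible representations of the Kauffman bracket skein algebra of any oriented surface of finite type when $A^2$ is a root of unity of odd order, and we compute their dimensions. The answer was known over a dense open set of characters. Over the reducible characters we find new families of representations, some of them invariant under the mapping class group. The proof is based on the integral of the small quantum group.
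\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The duality map at roots of unity}

Let $S$ be a connected oriented surface of genus $g$ with $p\geq0$ punctures. For $p>0$, the duality map of Fock and Goncharov~\cite{FG} attaches functions on a moduli space of local systems to laminations on~$S$. Allegretti and Kim~\cite{AK} quantized this map, and the positivity properties that they left open have since been proved~\cite{CKKO,MQ}.

This paper starts from another property established in~\cite{AK}. At a root of unity of odd order~$N$, the quantum element attached to $N\ell$ is the classical function attached to~$\ell$, evaluated on $N$th powers. The quantized algebra therefore lies over the classical moduli space, and one wants to know its representations over each point.

The algebra spanned by the quantum elements of all integral laminations is obtained from the skein algebra $\Sk(S)$ by adjoining, for each peripheral loop~$c$, a central unit $z$ with $z+z^{-1}=c$. So the question is one about~$\Sk(S)$. In this form it makes sense for closed surfaces too, and it is the classification problem studied by Bonahon and Wong in~\cite{BW1,BW2,BW3}.

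Throughout the paper, $N\geq3$ is odd, the parameter $A$ of the skein algebra is a primitive $2N$th root of unity, and $q=A^2$. A spin structure identifies the skein algebras at $A$ and $-A$~\cite{Barrett}, so this also covers the primitive $N$th roots. We put $G=SL_2(\mathbb{C})$, write $c_1,\dots,c_p$ for the positively oriented peripheral loops, and define $T_N$ by $T_N(z+z^{-1})=z^N+z^{-N}$.

\begin{theorem}[\cite{BW1,FKL1}]
\label{thm:shadow}
Every irreducible representation of $\Sk(S)$ is finite-dimensional and has the following invariants.
\begin{enumerate}
\item There is a semisimple homomorphism $\rho:\pi_1(S)\to G$, unique up to conjugacy, such that the skein obtained by threading $T_N$ along any knot $\gamma$ acts by $-\tr\rho(\gamma)$. It is called the \emph{shadow}.
\item The skein $-[c_i]$ acts by a scalar $w_i$ with $T_N(w_i)=\tr\rho(c_i)$. These scalars are the \emph{puncture weights}.
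\end{enumerate}
\end{theorem}

Frohman, Kania-Bartoszynska, and L\^e~\cite{FKL1} proved that generic values of these invariants determine a unique irreducible representation. Ganev, Jordan, and Safronov~\cite{GJS} showed that this holds for every irreducible shadow on a closed surface. For punctured surfaces it holds at the smooth points of the character varieties with fixed peripheral traces~\cite{FKL2}. At the other extreme, the Witten--Reshetikhin--Turaev (WRT) representation of a closed surface is irreducible with trivial shadow~\cite{BW4}. Reducible shadows were studied by Karuo and Korinman~\cite{KK}. To our knowledge, complete lists were available only for a few small surfaces~\cite{HP,Yu}.

\subsection{The present work}

We give the complete list for every surface and every shadow. Some notation is needed to state it.

A \emph{label} of a matrix $c\in G$ is a pair $(w,d)$ of the following kind. If $c\neq\pm1$, then $d=N$ and $w$ is any solution of $T_N(w)=\tr c$. If $c=\pm1$, then $d\in\{1,\dots,N\}$ and $w=\pm(q^d+q^{-d})$, with the same sign. A \emph{labeling} of $\rho$ is a choice of a label $(w_i,d_i)$ of $\rho(c_i)$ for each~$i$. On a closed surface there is one labeling, the empty one. Given a labeling, put
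\[
[n]=\frac{x^n-x^{-n}}{x-x^{-1}},\qquad f(x)=[N]^{2g-2}\prod_{i=1}^p[d_i],\qquad D=(2g-2)(N-1)+\sum_{i=1}^p(d_i-1).
\]
Let $\bar d_i$ be the odd one of $d_i$ and $N-d_i$. Let $\nu$ be the dimension of the $SO(3)$ WRT space of $S$ at level $N$~\cite{BHMV} with colors $\bar d_i-1$ at the punctures. We set $\nu=0$ if some $d_i=N$.

\begin{theorem}
\label{thm:main}
Let $\rho:\pi_1(S)\to G$ be semisimple. The irreducible representations of $\Sk(S)$ with shadow $\rho$ are the following, without repetition. In each case the puncture weights are the numbers $w_i$ of the labeling.
\begin{enumerate}
\item If $\rho$ is irreducible, there is one representation for each labeling. Its dimension is $N^{3g-3}d_1\cdots d_p$.

\item Suppose $\rho$ is diagonal and not central, and choose one of its two eigenlines. If $\rho(c_i)=\pm1$, put $z_i=\pm1$. Otherwise let $z_i$ be the solution of $z+z^{-1}=w_i$ whose $N$th power is the eigenvalue of $\rho(c_i)$ on that line. There is one representation for each labeling and each integer $j$ with
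\[
|j|\leq D,\qquad j\equiv D \pmod 2,\qquad q^jz_1\cdots z_p=1.
\]
Its dimension is $N^g$ times the coefficient of $x^j$ in $f(x)$.

\item Suppose $\rho$ is central. For each labeling with all $d_i$ odd and $\nu\neq0$, there is a WRT representation of dimension~$\nu$. There is one further representation for each labeling and each integer $k$ with
\[
0\leq kN\leq D,\qquad k\equiv D\pmod 2.
\]
Writing $u=y+y^{-1}$, its dimension $m_k$ is determined by
\begin{equation}
\label{eq:main}
\sum_km_k\frac{y^{k+1}-y^{-k-1}}{y-y^{-1}}=N^{g-1}\sum_{x^N=y}f(x)-\frac{\nu}{2}\Bigl((2+u)^{g-1}+(-1)^D(2-u)^{g-1}\Bigr).
\end{equation}
\end{enumerate}
\end{theorem}

For closed surfaces the statement is simpler. Recall that the \emph{Azumaya locus} is then the set of characters over which there is an irreducible representation of the largest possible dimension.

\begin{corollary}
\label{cor:closed}
Let $S$ be closed of genus $g\geq1$. Put $\kappa=\lfloor(g-1)(N-1)/N\rfloor$, and let $b_k$ be the coefficient of $x^{2kN}$ in $[N]^{2g-2}$.
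\begin{enumerate}
\item Over a noncentral diagonal character there are exactly $2\kappa+1$ irreducible representations. Their dimensions are $N^gb_k$ for $|k|\leq\kappa$.
\item Over a central character there are exactly $\kappa+2$. Their dimensions are $\nu$ and
\[
N^g(b_k-b_{k+1})-\nu\left[\binom{2g-2}{g-1+2k}-\binom{2g-2}{g+1+2k}\right],\qquad 0\leq k\leq\kappa.
\]
\item The Azumaya locus consists of the irreducible characters if $g\geq3$, and of the noncentral characters if $g\leq2$.
\item The irreducible representations whose isomorphism class is fixed by the mapping class group are exactly the $\kappa+2$ representations with trivial shadow.
\end{enumerate}
\end{corollary}

In genus two, the dimensions over a central character are $(N^3-N)/24$ and $(11N^3+N)/12$. For $g=N=3$ they are $1$, $400$, and $107$, and the dimensions over a noncentral diagonal character are $108$, $513$, and~$108$.

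We caution that all noncentral characters of a closed surface have been reported to be Azumaya points in every genus (see~\cite{KK}). Part~3 agrees with this for $g\leq2$ but not for $g\geq3$. The reason is that the natural module of dimension $N^{3g-3}$ over a diagonal character has a $\mathbb{Z}$-grading that is preserved by all skeins. The dimensions in part~1 match the graded Verlinde formula of~\cite{BCGP}.

The proof separates the representations into two kinds, according to whether they are annihilated by the skeins that contain the $(N-1)$st Jones--Wenzl projector. Those that are annihilated are the WRT representations. We show that each of the others is a multiplicity space for the stabilizer of $\rho$ acting on $\Lambda M$. Here $M$ is a simple module over a stated skein algebra and $\Lambda$ is the integral of the small quantum group. The problem then becomes one of counting projective summands of~$M$.

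The idea of taking invariants in two stages, first for the small quantum group and then for~$G$, comes from~\cite{GJS}. Our use of the integral is an instance of the Morita context of~\cite{CFM}. A related picture, in terms of sheaves of categories on the character stack, appears in~\cite{Kinnear}. We do not treat the case in which $A^2$ has even order.

\subsection{Organization}

Section~\ref{sec:prelim} collects the known results that we use about quantum groups and stated skein algebras, and describes two ideals of the skein algebra in terms of the integral. Section~\ref{sec:reduction} reduces the classification to a computation of the spaces~$\Lambda M$. Section~\ref{sec:main} carries out this computation and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:closed}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Quantum groups}
\label{sec:qg}

Put $q^{1/2}=-A$, which is a primitive $N$th root of unity. Let $\bar U$ be the De Concini--Kac form of $U_q(\mathfrak{sl}_2)$, with generators $E$, $F$, $K^{\pm1}$. The central subalgebra generated by $E^N$, $F^N$, $K^{\pm N}$ is the ring of functions on the big Bruhat cell $G^0\subset G$. For $c\in G^0$, let $\bar U_c$ be the corresponding quotient. The \emph{small quantum group} is the Hopf algebra $\fu=\bar U_1$.

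The simple $\bar U_c$-modules correspond to the labels $(w,d)$ of $c$, where $d$ is the dimension and $w$ is the eigenvalue of the Casimir element~\cite{DK}. If $c$ lies in the diagonal torus $\mathbb{T}\subset G^0$, then $E^N=F^N=0$ in $\bar U_c$, and $K^N$ is a fixed diagonal entry of~$c$. The module with label $(w,d)$ is then graded with character $[d]$, and $K$ acts in degree $j$ by~$zq^j$. Here $z$ is defined as in part~2 of Theorem~\ref{thm:main}.

\begin{definition}
A \emph{graded $\fu$-module} is a $\mathbb{Z}$-graded module on which $E$ and $F$ have degrees $2$ and $-2$, and $K$ acts in degree $j$ by~$q^j$. We write $\ch M\in\mathbb{Z}[x^{\pm1}]$ for its character and $M\langle n\rangle$ for its shift by $n\in N\mathbb{Z}$. We put $y=x^N$.
\end{definition}

Up to shift, the graded simple modules are $L_1,\dots,L_N$, with $\ch L_d=[d]$. Their projective covers are $P_N=L_N$ and, for $d<N$, modules $P_d$ with $\ch P_d=[N](x^{N-d}+x^{d-N})$. We write $V=L_2$ and $\psi=L_{N-1}$.

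Let $U$ be Lusztig's form of the quantum group, with divided powers. By a $U$-module we mean a locally finite module of type~1. Such a module $M$ restricts to a graded $\fu$-module. Its space of invariants $M^{\fu}$ is a rational $G$-module, in which degree $kN$ corresponds to weight~$k$.

We use the following standard facts about tilting modules, that is, direct sums of summands of tensor powers of~$V$ (see~\cite{Andersen}).
\begin{enumerate}
\item The modules $L_d$ and $P_d$ are tilting $U$-modules, and the $P_d$ are projective over~$U$. We have $L_N\otimes L_N=\bigoplus_{d\text{ odd}}P_d$.
\item A tensor product of modules $L_d$ is a direct sum of modules $L_d$ and projective modules. Up to projective summands, $\psi\otimes L_d$ equals $L_{N-d}$ for $d<N$.
\item The module $L_a\otimes L_b$ has the summand $L_{a+b-1}$ if $a+b-1\leq N$. It has the summand $L_N\otimes L_{a+b-N}$ if $a+b-1\geq N$.
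\end{enumerate}

Let $\Lambda\in\fu$ be a nonzero integral, so that $h\Lambda=\Lambda h=\varepsilon(h)\Lambda$ for $h\in\fu$. It has degree zero and $\varepsilon(\Lambda)=0$. It annihilates the simple modules and the $P_d$ with $d\neq1$, and it maps $P_1$ onto its one-dimensional socle.

\begin{lemma}
\label{lem:central}
The integral acts on every $U$-module $M$ by a $U$-linear map with image in $M^{\fu}$. In particular, $\Lambda M$ is a $G$-module.
\end{lemma}

\begin{proof}
The commutator with the divided power $E^{(N)}$ is a derivation $\delta$ of $\fu$ with values in $\ker\varepsilon$. Hence $h\,\delta(\Lambda)=\delta(h\Lambda)-\delta(h)\Lambda=\varepsilon(h)\delta(\Lambda)$, and $\delta(\Lambda)$ is a multiple of~$\Lambda$. It has degree $2N$, so it is zero. The same argument applies to $F^{(N)}$.
\end{proof}

We also need the decomposition of the adjoint representation.

\begin{theorem}[\cite{Ostrik}]
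\label{thm:ostrik}
As a graded $\fu$-module, the adjoint representation of $\fu$ is
\[
\bigoplus_{d\text{ odd}}P_d^{\oplus(N+d)/2}\ \oplus\bigoplus_{d\text{ odd},\,d<N}\bigl(L_d\oplus L_d\oplus L_{N-d}\langle N\rangle\oplus L_{N-d}\langle-N\rangle\bigr)^{\oplus(N-d)/2}.
\]
Its character is $N[N]^2$.
\end{theorem}

\subsection{The stated skein algebra}

Multiplying each link by $(-1)^{\#\text{components}}$ identifies $\Sk(S)$ with the skein algebra of the ribbon category of tilting modules~\cite{Sikora}. We use this normalization from now on. Thus $[c_i]$ acts by $w_i$, and threading $T_N$ along $\gamma$ gives $\tr\rho(\gamma)$.

Let $S^\circ$ be the complement of an open disk in $S$, with a base point on its boundary circle~$\partial$. Choose standard simple generators of the free group $\pi_1(S^\circ)$, so that
\begin{equation}
\label{eq:boundary}
\partial=[a_1,b_1]\cdots[a_g,b_g]\,c_1\cdots c_p.
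\end{equation}
Let $\cL$ be the stated skein algebra of $S^\circ$ with one boundary edge at the base point~\cite{Le}. It is spanned by tangles that end over this edge and carry a vector of $V^{\otimes n}$ at their $n$ endpoints. It is a $U$-module algebra with even weights, and we denote the action by~$\act$. The construction is functorial for embeddings of surfaces that preserve the edge. We write $\cO$ and $\cD$ for the algebras obtained when $S^\circ$ is a once-punctured disk and a one-holed torus, respectively. Each simple based loop gives a homomorphism $\cO\to\cL$.

\begin{definition}
A homomorphism $\rho:\pi_1(S^\circ)\to G$ is in \emph{good position} if, for every $k$, it sends the product of the first $k$ of the $g+p$ factors in~\eqref{eq:boundary} into~$G^0$.
\end{definition}

Diagonal homomorphisms are in good position. So is a generic conjugate of any homomorphism, since every conjugacy class meets~$G^0$. The next theorem lists the known properties of $\cL$ that we use.

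\begin{theorem}
\label{thm:known}
\mbox{}
\begin{enumerate}
\item (\cite{Le,Korinman,Faitg2}) The $U$-module $\cO$ is the quantum coordinate ring of $G$ with the coadjoint action. It is generated as an algebra by the matrix coefficients of~$V$. Multiplying the copies of $\cO$ along the generators gives a $U$-linear bijection $\cO^{\otimes(2g+p)}\to\cL$. The natural map $\Sk(S^\circ)\to\cL$ is injective.

\item (\cite{KQ,BR,GJS}) There is a central subalgebra $Z\subset\cL$, contained in $\cL^{\fu}$, which is $G$-equivariantly isomorphic to the ring of functions on $\Hom(\pi_1(S^\circ),G)$. It is compatible with embeddings and with the bijection in part~1, and $\cL$ is finite over~$Z$. Threading $T_N$ along a knot gives its trace function in~$Z^G$. We write $\cL_\rho$ for the fiber of $\cL$ at~$\rho$.

\item (\cite{BR,BFR,GJS}) The algebra $\cO$ is a left coideal subalgebra of $\bar U$, with $\cO_c=\bar U_c$ for $c\in G^0$, and the loop around the puncture is the Casimir element. The homomorphism $\mu:\cO\to\cL$ given by $\partial$ satisfies
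\begin{equation}
\label{eq:moment}
\mu(h)\,a=\sum(h_{(1)}\act a)\,\mu(h_{(2)}),\qquad h\in\cO,\ a\in\cL.
\end{equation}

\item (\cite{GJS}) If $[a,b]\in G^0$, then $\cD_{a,b}$ is the endomorphism algebra of a vector space $H_{a,b}$ of dimension~$N^3$. By~\cite{Alekseev,Faitg1}, the space $H_{1,1}$ is a graded $\cD$-module on which $\fu$ acts through $\mu$ by the adjoint representation.

\item (The Alekseev isomorphism \cite{Alekseev,BR,BFR}) If $\rho$ is in good position, then
\[
\cL_\rho\cong\cD_{a_1',b_1'}\otimes\dots\otimes\cD_{a_g',b_g'}\otimes\bar U_{c_1'}\otimes\dots\otimes\bar U_{c_p'},
\]
and $\mu$ corresponds to the iterated coproduct. Here $(a_j',b_j')$ is conjugate to $(\rho(a_j),\rho(b_j))$ and $c_i'$ is conjugate to $\rho(c_i)$. All $[a_j',b_j']$ and $c_i'$ lie in $G^0$, and the loop $c_i$ is the Casimir element of its factor. If $\rho$ is diagonal, then no conjugation occurs and the isomorphism is graded.
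\end{enumerate}
\end{theorem}

The same statements hold for any ordering of the handles and punctures in~\eqref{eq:boundary}. By parts~4 and~5, the simple $\cL_\rho$-modules for $\rho$ in good position correspond to the labelings of~$\rho$. They have the form
\begin{equation}
\label{eq:M}
M=H_{a_1',b_1'}\otimes\dots\otimes H_{a_g',b_g'}\otimes M_1\otimes\dots\otimes M_p,\qquad\dim M=N^{3g}d_1\cdots d_p,
\end{equation}
where $M_i$ is the simple module with label $(w_i,d_i)$.

\subsection{Two ideals of the skein algebra}

\begin{lemma}
\label{lem:span}
If $X$ is a finite-dimensional tilting module, then $\Hom_U(X,\cL)$ is spanned by skeins in $S^\circ\times[0,1]$ with one endpoint colored by~$X$.
\end{lemma}

\begin{proof}
Filter $\cO$ by the degree in the matrix coefficients of~$V$. The $n$th graded piece is $\nabla_n\otimes\nabla_n$, where the dual Weyl module $\nabla_n$ is the $n$th quantum symmetric power of~$V$. Placing states on $n$ parallel strands gives the natural surjection $V^{\otimes n}\otimes V^{\otimes n}\to\nabla_n\otimes\nabla_n$.

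The kernel of $V^{\otimes n}\to\nabla_n$ has a good filtration, and good filtrations are preserved by tensor products. So each graded piece of $\cL=\cO^{\otimes(2g+p)}$ is the quotient of a sum of tensor powers of $V$ by a submodule $C$ with a good filtration. Since $\operatorname{Ext}^1_U(X,C)=0$, the leading term of a map $X\to\cL$ lifts to these tensor powers. The lift is a combination of tangles by Schur--Weyl duality. We subtract the resulting skein and use induction on the degree.
\end{proof}

Let $J(S)\subset\Sk(S)$ be the ideal spanned by the skeins having a strand colored by~$L_N$, and put $J=J(S^\circ)$. Let $I$ be the kernel of the surjection $\Sk(S^\circ)\to\Sk(S)$, which maps $J$ onto $J(S)$. We also put
\[
Q=\cL^{\fu},\qquad\fJ=\Lambda\act\cL,\qquad\fK=\cL\,\mu(\ker\varepsilon).
\]
The group $G$ acts on the algebra $Q$, and $Q$ is finite over~$Z$. By~\eqref{eq:moment}, $Q$ commutes with the image of~$\mu$. Together with Lemma~\ref{lem:central}, this shows that $\fJ$ and $\Lambda\act\fK$ are $G$-stable two-sided ideals of~$Q$.

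\begin{lemma}
\label{lem:ideals}
We have $\Sk(S^\circ)=Q^G$, \ $J=\fJ^G$, and $(\Lambda\act\fK)^G\subset I\subset\fK$.
\end{lemma}

\begin{proof}
The first statement follows from Lemma~\ref{lem:span} with $X=L_1$ and from part~1 of Theorem~\ref{thm:known}.

Consider a skein with a strand colored by $L_N$. Moving this strand to the boundary edge and cutting it factors the skein as $L_1\to L_N\otimes L_N\to\cL$. The middle module is projective, so its invariants lie in the image of~$\Lambda$. Hence $J\subset\fJ^G$. Conversely, let $s\in\fJ^G$. The map $P_1\to\mathbb{C}s$ lifts along the surjection $\Lambda:\cL\to\fJ$ to a map $\phi:P_1\to\cL$. Then $s\in\Lambda\act\phi(P_1)=\phi(\Lambda P_1)$, so $s$ factors as $L_1\to P_1\to\cL$. Since $P_1$ is a summand of $L_N\otimes L_N$, Lemma~\ref{lem:span} gives $s\in J$.

The ideal $I$ is spanned by the differences between a link and the result of sliding one of its strands across the removed disk. Consider the $U$-linear map
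\[
\sigma:\cL\otimes(V^*\otimes V)\to\cL,\qquad a\otimes h\mapsto a\,\mu(h-\varepsilon(h)),
\]
where $h$ is regarded as a matrix coefficient. Cutting the sliding strand at the boundary edge writes such a difference as the image under $\sigma$ of the invariant defined by a tangle with two endpoints. By Lemma~\ref{lem:span}, these tangles span all invariants. Thus $I=\sigma\bigl((\cL\otimes V^*\otimes V)^U\bigr)$.

The elements $h-\varepsilon(h)$ generate $\ker\varepsilon$ as a left ideal, so the image of $\sigma$ is~$\fK$. This gives $I\subset\fK$. Moreover, $\sigma$ maps the $G$-module $\Lambda\act(\cL\otimes V^*\otimes V)$ onto $\Lambda\act\fK$. It is therefore surjective on their $G$-invariants, which gives $(\Lambda\act\fK)^G\subset I$.
\end{proof}

\section{Reduction to the integral}
\label{sec:reduction}

\subsection{The WRT representations}

\begin{proposition}
\label{prop:WRT}
The simple $\Sk(S)$-modules annihilated by $J(S)$ all have central shadow. Over each central shadow, they are the WRT representations listed in part~3 of Theorem~\ref{thm:main}.
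\end{proposition}

\begin{proof}
The quotient $\Sk(S)/J(S)$ is the skein algebra of the semisimple quotient of the tilting category. This ribbon category is the product of two categories. One is the $SO(3)$ modular category, whose simple objects are the $L_d$ with $d<N$ odd. The other is the symmetric category generated by~$\psi$. So $\Sk(S)/J(S)$ is the tensor product of two skein algebras.

The first is the product of the endomorphism algebras of the WRT spaces of $S$, taken over all colorings of the punctures~\cite{AS,BHMV}. The second is a commutative twisted group algebra of $H_1(S;\mathbb{Z}/2)$, generated by knots colored by~$\psi$. The group $H^1(S;\mathbb{Z}/2)$ permutes its characters simply transitively.

In the skein algebra of the solid torus we have $T_N(V)=V\cdot L_N-2\psi$. Modulo $J(S)$, threading $T_N$ along a knot therefore gives $-2$ times the same knot colored by~$\psi$. It follows that the shadow of a simple module determines the character of the second factor, and that all its traces are $\pm2$. A semisimple homomorphism with all traces $\pm2$ is central: if it were irreducible, its image would be finite by Burnside's theorem, and hence contained in~$\{\pm1\}$.

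Twisting by $H^1(S;\mathbb{Z}/2)$ shows that each central shadow comes from exactly one character. For the trivial shadow, a loop around a puncture colored by $L_d$ acts by $q^d+q^{-d}$, as required.
\end{proof}

\begin{corollary}
\label{cor:unit}
If $\rho:\pi_1(S^\circ)\to G$ has noncentral character, then there is $t\in\cL$ such that $\Lambda\act t$ lies in $Z^G$ and does not vanish at~$\rho$.
\end{corollary}

\begin{proof}
By the proposition applied to $S^\circ$, the finite $Z^G$-module $\Sk(S^\circ)/J$ is supported at the central characters. So it is annihilated by a function that does not vanish at~$\rho$. This function lies in $J\subset\Lambda\act\cL$.
\end{proof}

\subsection{Invariants of the classical group}

Let $\rho:\pi_1(S^\circ)\to G$ be semisimple, and assume that it is diagonal if it is reducible. Its stabilizer $\Gamma$ is $\{\pm1\}$, $\mathbb{T}$, or~$G$, and it acts on the fiber $Q_\rho$ of the $Z$-module~$Q$. The element $-1$ acts trivially because $\cL$ has even weights.

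Since $\Gamma/\{\pm1\}$ is connected, $\Gamma$ fixes the isomorphism class of each simple $Q_\rho$-module~$B$. The resulting projective action of $\Gamma$ on $B$ lifts to a linear action, and we fix a lift.

\begin{lemma}
\label{lem:clifford}
The simple $\Sk(S^\circ)$-modules with shadow $\rho$ are, without repetition, the nonzero spaces $\Hom_\Gamma(\tau,B)$. Here $B$ runs over the simple $Q_\rho$-modules and $\tau$ over the irreducible representations of~$\Gamma$. If $\mathfrak{a}\subset Q$ is a $G$-stable two-sided ideal, then $\mathfrak{a}^G$ annihilates such a space if and only if $\mathfrak{a}$ annihilates~$B$.
\end{lemma}

\begin{proof}
Let $\mathfrak{p}\subset Z$ be the ideal of the closed orbit $G\rho$, and let $\mathfrak{m}=\mathfrak{p}^G$. The module $Q/\mathfrak{p}Q$ is an equivariant sheaf on $G/\Gamma$ with fiber~$Q_\rho$. Since $G$ is reductive, we get a surjection of finite-dimensional algebras
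\begin{equation}
\label{eq:surj}
Q^G/\mathfrak{m}Q^G=(Q/\mathfrak{m}Q)^G\longrightarrow(Q/\mathfrak{p}Q)^G=Q_\rho^\Gamma.
\end{equation}

We claim that its kernel is nilpotent. By Krull's theorem, the submodule $\bigcap_n\mathfrak{p}^n(Q/\mathfrak{m}Q)$ has support disjoint from~$G\rho$. This support is closed and $G$-stable, and it lies in the fiber over $\mathfrak{m}$, where every orbit has $G\rho$ in its closure. So the submodule is zero. By finite-dimensionality, $(\mathfrak{p}^n(Q/\mathfrak{m}Q))^G=0$ for large~$n$, and the claim follows.

Next, dividing $Q_\rho$ by its radical gives a surjection from $Q_\rho^\Gamma$ onto $\prod_B\End_\Gamma(B)$, again with nilpotent kernel. The simple modules of this product are the stated spaces.

Finally, the image of $\mathfrak{a}$ in $\End(B)$ is either zero or everything. By the argument that gave~\eqref{eq:surj}, $\mathfrak{a}^G$ maps onto the $\Gamma$-invariants of this image.
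\end{proof}

\subsection{Invariants of the small quantum group}

\begin{definition}
An $\cL$-module $M$ is \emph{admissible} if the action of $\cO$ through $\mu$ factors through the surjection $\cO\to\fu$.
\end{definition}

An $\cL_\rho$-module is admissible if and only if $\rho(\partial)=1$, that is, $\rho$ comes from~$\pi_1(S)$. An admissible module is a $\fu$-module, and~\eqref{eq:moment} says that $h(am)=\sum(h_{(1)}\act a)(h_{(2)}m)$. In particular, $Q$ preserves $\Lambda M$, and
\begin{equation}
\label{eq:norm}
(\Lambda\act a)\,v=\Lambda\,a\,v\qquad\text{for }a\in\cL,\ v\in M^{\fu}.
\end{equation}

\begin{lemma}
\label{lem:morita}
The assignment $M\mapsto\Lambda M$ is a bijection from the simple admissible $\cL$-modules with $\Lambda M\neq0$ to the simple $Q$-modules $B$ with $\fJ B\neq0$ and $(\Lambda\act\fK)B=0$.
\end{lemma}

\begin{proof}
Let $M$ be simple and admissible, and let $0\neq v\in\Lambda M$. By~\eqref{eq:norm}, we have $\fJ v=\Lambda\cL v=\Lambda M$. So $\Lambda M$ is a simple $Q$-module on which $\fJ$ acts nontrivially. It is annihilated by $\fK$ because it consists of invariant vectors.

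Conversely, let $B$ be as in the statement. Both $\cL$ and $\fu$ act on $\widetilde M=\cL\otimes_QB$ through the first factor. Define a $Q$-linear map $\pi:\widetilde M\to B$ by $\pi(a\otimes b)=(\Lambda\act a)b$. Then
\[
\Lambda m=1\otimes\pi(m),\qquad\pi(hm)=\varepsilon(h)\pi(m)\quad(h\in\fu).
\]
By the second identity, the subspace $\widetilde M_0=\{m:\pi(\cL m)=0\}$ is stable under both $\cL$ and~$\fu$. It is proper because $\fJ B\neq0$. A subspace that is stable under both actions and not contained in $\widetilde M_0$ maps onto $B$ under~$\pi$. By the first identity it contains $1\otimes B$, so it is all of~$\widetilde M$. Thus $M=\widetilde M/\widetilde M_0$ is the unique simple quotient for the joint action, and $\Lambda M\cong B$.

The hypothesis $(\Lambda\act\fK)B=0$ says that $\mu(\ker\varepsilon)\otimes B\subset\widetilde M_0$. So~\eqref{eq:moment} gives $\mu(h)(a\otimes b)=(h\act a)\otimes b$ in~$M$. Hence $M$ is admissible, and it is simple as an $\cL$-module. Any simple admissible module $M'$ with $\Lambda M'\cong B$ is a quotient of $\widetilde M$ for the joint action, so it is isomorphic to~$M$.
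\end{proof}

We can now describe all representations that are not covered by Proposition~\ref{prop:WRT}.

\begin{proposition}
\label{prop:bijection}
Let $\rho:\pi_1(S)\to G$ be semisimple and in good position, and diagonal if it is reducible. The simple $\Sk(S)$-modules with shadow $\rho$ that are not annihilated by $J(S)$ are, without repetition, the nonzero spaces
\[
\Hom_\Gamma(\tau,\Lambda M),
\]
where $M$ is the module~\eqref{eq:M} of a labeling of $\rho$ and $\tau$ is an irreducible representation of~$\Gamma$.
\end{proposition}

\begin{proof}
These modules are the simple $\Sk(S^\circ)$-modules with shadow $\rho$ that are annihilated by $I$ and not by~$J$. Write such a module as $\Hom_\Gamma(\tau,B)$ using Lemma~\ref{lem:clifford}. By that lemma and Lemma~\ref{lem:ideals}, we have $\fJ B\neq0$ and $(\Lambda\act\fK)B=0$. So $B=\Lambda M$ for a unique simple admissible $M$, and $Z$ acts on $M$ through~$\rho$.

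Conversely, if $B=\Lambda M\neq0$, then $\fK$ annihilates $B$ and $\fJ$ does not. By the same two lemmas, each nonzero space $\Hom_\Gamma(\tau,B)$ is annihilated by $I$ and not by~$J$.
\end{proof}

\begin{lemma}
\label{lem:projective}
Let $M$ be a finite-dimensional admissible $\cL_\rho$-module, where $\rho$ has noncentral character, and let $t$ be as in Corollary~\ref{cor:unit}. Then $M$ is projective over~$\fu$, and $\Lambda t/(\Lambda\act t)$ acts on $M$ as an idempotent with image~$\Lambda M$.
\end{lemma}

\begin{proof}
The element $\Lambda\act t$ acts on $M$ by a nonzero scalar. So the unit map $\mathbb{C}\to\End(M)=M\otimes M^*$ factors through the free module $\fu$, by the maps $1\mapsto\Lambda$ and $h\mapsto(h\act t)/(\Lambda\act t)$. It follows that $M$ is a summand of the projective module $\fu\otimes M$. The second statement follows from~\eqref{eq:norm}.
\end{proof}

\section{Main result}
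\label{sec:main}

\subsection{Counting projective summands}

For a Laurent polynomial $\chi(x)$, put
\[
\Pi(\chi)=\frac1N\sum_{x^N=y}\frac{\chi(x)}{[N]^2}.
\]
In other words, we keep the terms of $(x-x^{-1})^2\chi(x)$ whose exponents are divisible by $N$, and divide by $(y-y^{-1})^2=u^2-4$. The operation $\Pi$ is linear over $\mathbb{Z}[y^{\pm1}]$.

\begin{lemma}
\label{lem:Pi}
Suppose a graded $\fu$-module $M$ is the direct sum of a projective module and a sum $M'$ of nonprojective simple modules. Then $\ch(\Lambda M)=\Pi(\ch M)-\Pi(\ch M')$. Moreover,
\[
\Pi([1])=\frac{-2}{u^2-4},\qquad\Pi([N-1])=\frac{u}{u^2-4},\qquad\Pi([d])=0\quad(1<d<N-1).
\]
\end{lemma}

\begin{proof}
The three formulas follow from $(x-x^{-1})^2[d]=x^{d+1}-x^{d-1}-x^{1-d}+x^{-d-1}$. For $d<N$ and $e=N-d$, we have
\[
(x-x^{-1})^2\ch P_d=(y-y^{-1})(x^{e+1}-x^{e-1}+x^{1-e}-x^{-e-1}).
\]
So $\Pi(\ch P_1)=1$ and $\Pi(\ch P_d)=0$ for $1<d<N$. Likewise $\Pi(\ch P_N)=0$. Thus $\Pi(\ch P)=\ch(\Lambda P)$ for every graded projective module $P$. Since $\Lambda M'=0$, the lemma follows.
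\end{proof}

\subsection{Reducible shadows}

\begin{lemma}
\label{lem:handle}
For $a,b\in\mathbb{T}$, the space $H_{a,b}$ has a grading with character $N[N]^2$ that makes it both a graded $\cD$-module and a graded $\fu$-module.
\end{lemma}

\begin{proof}
The matrix algebras $\cD_{a,b}$ form a graded family over the connected variety $\mathbb{T}\times\mathbb{T}$. The grading derivation is the commutator with a unique traceless element $\delta$, which depends algebraically on $(a,b)$. The eigenvalues of $\delta$ on $H_{a,b}$ differ by integers and sum to zero, so they are constant. By Theorem~\ref{thm:ostrik}, they are integers with generating function~$N[N]^2$.

The operator $\mu(K)q^{-\delta}$ is central, so it is a scalar, and its $N$th power is~$1$. It is therefore constant, and it equals $1$ at $(a,b)=(1,1)$.
\end{proof}

\begin{proposition}
\label{prop:diagonal}
Let $\rho:\pi_1(S)\to\mathbb{T}$ be noncentral, and let $M$ be the module of a labeling. Then $M$ is a graded $\cL$-module. The degree $j$ part of $\Lambda M$ is zero unless $q^jz_1\cdots z_p=1$. In that case its dimension is $N^g$ times the coefficient of $x^j$ in~$f(x)$.
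\end{proposition}

\begin{proof}
By~\eqref{eq:M} and Lemma~\ref{lem:handle}, the module $M$ is graded with character $N^g[N]^2f(x)$, and $K$ acts in degree $j$ by $q^jz_1\cdots z_p$. Since $K^N=1$, we have $z_1\cdots z_p=q^n$ for some integer~$n$. Shifting the grading by $n$ makes $M$ a graded $\fu$-module, which is projective by Lemma~\ref{lem:projective}.

Since $\rho$ is not central, either $g\geq1$ or at least two $d_i$ equal~$N$. So $f$ is a Laurent polynomial. By Lemma~\ref{lem:Pi}, the shifted character of $\Lambda M$ consists of the terms of $N^gx^nf(x)$ with exponent divisible by~$N$.
\end{proof}

\begin{proposition}
\label{prop:trivial}
Let $\rho$ be trivial, and let $M$ be the module of a labeling. Then $\ch(\Lambda M)$ is the right-hand side of~\eqref{eq:main}. The coefficient $m_k$ is nonzero if and only if $0\leq kN\leq D$ and $k\equiv D\pmod2$.
\end{proposition}

\begin{proof}
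We have $M=H_{1,1}^{\otimes g}\otimes L_{d_1}\otimes\dots\otimes L_{d_p}$, so $\Pi(\ch M)$ is the first term in~\eqref{eq:main}. If some $d_i=N$, then $M$ is projective and $\nu=0$, and the formula holds.

Assume that all $d_i<N$, and put $\Phi=\bigoplus_{d\text{ odd},\,d<N}L_d\otimes L_d$. Up to projective summands, $\Phi$ is the sum of $(N-d)/2$ copies of $L_d$ for each odd $d<N$. So Theorem~\ref{thm:ostrik} shows that, up to projective summands,
\[
M\cong\Bigl(\Phi^{\otimes g}\otimes\bigotimes_iL_{\bar d_i}\Bigr)\otimes\bigl(L_1\oplus L_1\oplus\psi\langle N\rangle\oplus\psi\langle-N\rangle\bigr)^{\otimes g}\otimes\psi^{\otimes e},
\]
where $e$ is the number of even $d_i$, so that $e\equiv D\pmod 2$. The nonprojective summands of the first factor are modules $L_d$ with $d$ odd, and $L_1$ occurs $\nu$ times. Only these $\nu$ summands contribute to $\Pi(\ch M')$. Using $\psi^2=1$, write $(2+u\psi)^g\psi^e=\alpha+\beta\psi$. Then Lemma~\ref{lem:Pi} gives
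\[
\Pi(\ch M')=\nu\,\frac{-2\alpha+u\beta}{u^2-4}=\frac\nu2\Bigl((2+u)^{g-1}+(-1)^D(2-u)^{g-1}\Bigr).
\]
This proves the formula.

We now determine when $m_k\neq0$. The degrees of $M$ are at most $D+2N-2$ and have the parity of~$D$. If $m_k\neq0$, then $\Lambda M$ is nonzero in degree $kN$, so $M$ has the summand $P_1\langle kN\rangle$. Its top degree is $kN+2N-2$, and the stated conditions follow.

Conversely, assume that they hold. By Theorem~\ref{thm:ostrik}, $H_{1,1}$ is isomorphic to the restriction of a $U$-module having $L_N\otimes L_N$ as a summand. Indeed, $L_{N-d}\langle N\rangle\oplus L_{N-d}\langle-N\rangle$ is the restriction of the tensor product of $L_{N-d}$ with the Frobenius twist of~$\mathbb{C}^2$. So $M$ is the restriction of a $U$-module with a summand that is a tensor product of modules $L_d$, of total highest weight $D+2N-2$.

By repeated use of fact~3 of Section~\ref{sec:qg}, this summand has in turn a summand $L_N\otimes X$, where $X$ is a tensor product of modules $L_d$ of total highest weight $D+N-1$. By Lemma~\ref{lem:central}, the complementary summands make a nonnegative contribution to~$m_k$. Write $\ch X=\sum_ar_a[a]$. Then
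\[
\ch\Lambda(L_N\otimes X)=\Pi([N]\ch X)=\sum_kr_{(k+1)N}\frac{y^{k+1}-y^{-k-1}}{y-y^{-1}}.
\]
The number $r_{(k+1)N}$ is the multiplicity of the highest weight $(k+1)N-1$ in a tensor product of irreducible $G$-modules. The highest weight of each factor is at most $N-1$, hence at most $(k+1)N-1$. The sum of these highest weights is $D+N-1$, which is at least $(k+1)N-1$ and has the same parity. By the Clebsch--Gordan rule, $r_{(k+1)N}>0$.
\end{proof}

\subsection{Irreducible shadows}

Over an irreducible shadow there is no grading to use. We deform to a diagonal shadow instead. Write $n(\rho)$ for the number of punctures with $\rho(c_i)\neq\pm1$.

\begin{lemma}
\label{lem:deform}
Let $\rho:\pi_1(S)\to G$ be in good position and have noncentral character. If $n(\rho)\geq2$ and $2g+n(\rho)\geq3$, then $\dim\Lambda M=N^{-3}\dim M$ for every simple $\cL_\rho$-module~$M$.
\end{lemma}

\begin{proof}
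Suppose first that $\rho$ is diagonal. Then $f$ is divisible by $[N]$, whose exponents represent each class modulo $N$ once. So the coefficients of $f$ in any one class add up to $f(1)/N$. Proposition~\ref{prop:diagonal} gives $\dim\Lambda M=N^{g-1}f(1)=N^{-3}\dim M$.

In general, put $n=n(\rho)$. The homomorphisms that agree with $\rho$ at its central punctures form a variety isomorphic to $G^{2g+n-1}$. Let $R$ be the open subset of those that are in good position, have noncentral character, and are noncentral at the other $n$ punctures. It is irreducible, and it contains a diagonal homomorphism because $n\geq2$. Let $Y\to R$ be the finite flat cover that records a solution $w_i$ of $T_N(w_i)=\tr\rho(c_i)$ at each of these $n$ punctures. Every irreducible component of $Y$ maps onto~$R$.

Keep the labels of $M$ at the central punctures. Each point $\eta\in Y$ then determines a simple module $M_\eta$, of the same dimension as~$M$. The algebras $\End(M_\eta)$ are the fibers of a quotient of the pullback of $\cL$ to the reduced variety~$Y$. This quotient has constant rank, so it is an Azumaya algebra. By Lemma~\ref{lem:projective}, $\dim\Lambda M_\eta$ is locally the reduced trace of an idempotent section. It is therefore constant on each component of~$Y$, and we have computed it at the diagonal points.
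\end{proof}

\begin{lemma}
\label{lem:curve}
If $g\geq1$ and $\rho$ is irreducible, then some nonseparating simple closed curve has trace different from~$\pm2$.
\end{lemma}

\begin{proof}
Suppose not. Nonseparating simple loops generate $\pi_1(S)$, so one of them, say $b$, has $\rho(b)=\pm(1+e)$ with $e$ nilpotent and nonzero. Let $a$ be a simple loop that meets $b$ once, transversely at the base point. All the loops $ab^k$ are simple and nonseparating. So $\tr\rho(a)+k\tr(\rho(a)e)$ is bounded in~$k$. Hence $\tr(\rho(a)e)=0$, which means that $\rho(a)$ preserves $\ker e$. These loops $a$, together with $b$, generate $\pi_1(S)$. So $\rho$ is reducible, a contradiction.
\end{proof}

\begin{proposition}
\label{prop:irreducible}
Let $\rho:\pi_1(S)\to G$ be irreducible. We can choose the generators in~\eqref{eq:boundary} and conjugate $\rho$ into good position so that $\dim\Lambda M=N^{-3}\dim M$ for every simple $\cL_\rho$-module~$M$.
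\end{proposition}

\begin{proof}
If $g=0$, then irreducibility forces $n(\rho)\geq3$, and Lemma~\ref{lem:deform} applies.

Let $g\geq1$. By Lemma~\ref{lem:curve}, we may choose the generators so that $\tr\rho(a_1)\neq\pm2$. Cut $S$ along~$a_1$. The resulting surface $S'$ has genus $g-1$ and two new peripheral loops, $a_1$ and $b_1a_1^{-1}b_1^{-1}$. The inclusion gives a homomorphism $\cL'\to\cL$ that is compatible with~$\mu$. The restriction $\rho'$ of $\rho$ has noncentral character, and $n(\rho')=n(\rho)+2$.

Conjugate $\rho$ so that both $\rho$ and $\rho'$ are in good position. The composition factors of $M$ as an $\cL'$-module are projective over $\fu$ by Lemma~\ref{lem:projective}. So $\dim\Lambda M$ is the sum of their contributions. If $g\geq2$ or $n(\rho)\geq1$, then Lemma~\ref{lem:deform} applies to each factor, and we are done.

It remains to treat $g=1$ and $n(\rho)=0$. Here $[\rho(a_1),\rho(b_1)]$ is central, and it equals $-1$ by irreducibility. After conjugation, both new loops have monodromy $c=\operatorname{diag}(i,-i)$. Then $\rho'$ is diagonal, and $\rho$ and $\rho'$ are in good position.

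The algebra $\cD_{\rho(a_1),\rho(b_1)}$ is free over its subalgebra $\bar U_c$ along~$a_1$, and $\bar U_c$ is a product of $N$ matrix algebras of equal size. So the loop $a_1$ has $N$ eigenvalues on $M$, all with the same multiplicity. The two new loops are isotopic in $S$ as unoriented curves, so they have the same weight on each composition factor. Counting dimensions, we see that $M$ has $N$ composition factors, one for each eigenvalue.

Each factor has the labels of $M$ at the old punctures, and the same value $z$ at the two new ones. As the factor varies, $z$ runs over the $N$th roots of a fixed diagonal entry of~$c$. Since $N$ is odd, $z^2$ takes $N$ distinct values. Hence each integer $j$ satisfies the condition of Proposition~\ref{prop:diagonal} for exactly one factor. For $S'$ we have $f=\prod_i[d_i]$, the product being over the old punctures. Therefore $\dim\Lambda M=\prod_id_i=N^{-3}\dim M$.
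\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:WRT} and~\ref{prop:bijection}, the irreducible representations with shadow $\rho$ are the nonzero spaces $\Hom_\Gamma(\tau,\Lambda M)$, together with the WRT representations when $\rho$ is central. The loop $c_i$ acts on $M$ by $w_i$, by part~5 of Theorem~\ref{thm:known}.

1. If $\rho$ is irreducible, then $\Gamma=\{\pm1\}$ acts on $\Lambda M$ by scalars. So each labeling gives the single module $\Lambda M$. Its dimension is $N^{3g-3}d_1\cdots d_p$ by Proposition~\ref{prop:irreducible}.

2. If $\rho$ is diagonal and not central, then $\Gamma=\mathbb{T}$. Its weight spaces in $\Lambda M$ are the graded pieces, whose dimensions are given by Proposition~\ref{prop:diagonal}. The Laurent polynomial $f$ is a product of factors $[d]$ and has degree~$D$. So the coefficient of $x^j$ is nonzero exactly when $|j|\leq D$ and $j\equiv D\pmod2$. Changing the eigenline inverts all the $z_i$ and replaces $j$ by~$-j$, so the statement does not depend on this choice.

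3. The group $H^1(S;\mathbb{Z}/2)$ acts on $\Sk(S)$ by automorphisms. It permutes the central shadows transitively and changes the signs of the puncture weights accordingly. So we may assume that $\rho$ is trivial, and then $\Gamma=G$. The character of the $G$-module $\Lambda M$ agrees with its graded character up to a power of~$y$. Both are invariant under $y\mapsto y^{-1}$, so they are equal. Hence the irreducible $G$-module of highest weight $k$ occurs with multiplicity~$m_k$. Proposition~\ref{prop:trivial} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
Parts~1 and~2 are the case $p=0$ of the theorem. For part~2, note that the coefficient of $y^n$ in $(2\pm u)^{g-1}$ is $(\pm1)^n\binom{2g-2}{g-1+n}$. Part~3 follows by comparing dimensions, since $\kappa=0$ exactly when $g\leq2$.

For part~4, lift a mapping class to $S^\circ$, fixing~$\partial$. It acts on $\cL$, commuting with $U$ and fixing the image of $\mu$ and the trivial homomorphism. So it fixes the isomorphism class of the unique simple module $M$ over the trivial homomorphism. It therefore fixes the class of each $\Hom_G(\tau,\Lambda M)$. It also fixes the WRT representation, which is the only remaining one.

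Conversely, consider a representation whose class is fixed, and let $\rho$ be its shadow. All nonseparating simple closed curves have the same trace~$s$. Applying the trace identity to $a_1$ and $b_1$ gives $s^2=2s$. If $s=2$, then $\rho$ is reducible by Lemma~\ref{lem:curve}, and hence trivial.

If $s=0$, then $\rho(a_1)$ and $\rho(b_1)$ anticommute, so $g\geq2$. The images of $1$, $a_1$, $b_1$, $a_1b_1$ then span all $2\times2$ matrices. For each of these four loops $\gamma$, one of $\gamma a_2^{\pm1}$ is homotopic to a nonseparating simple curve. Since $\rho(a_2)^{-1}=-\rho(a_2)$, we get $\tr\rho(\gamma a_2)=0$ in all four cases. This forces $\rho(a_2)=0$, which is absurd.
\end{proof}

\end{document}
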